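\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corol}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}

\title[Area-preserving Cremona transformations]
{Generators for the area-preserving Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The plane Cremona group is generated by linear maps and one quadratic
involution. We find generators for the subgroup preserving
$dx\wedge dy$: a rotation, one involution, and the rational shears.
We deduce that Klein's conjecture on birational contact transformations
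holds for every transformation that preserves the contact form up to a
constant.
\end{abstract}

\maketitle


\section{Introduction}\label{intro}

A birational map $g$ of $\Cbb^2$ is {\em area-preserving\/} if
$g^*(dx\wedge dy)=dx\wedge dy$, that is, if the rational $1$-form
$g^*(y\,dx)-y\,dx$ is closed. It is {\em exact\/} if this form is the
differential of a rational function. Both conditions define subgroups of
the Cremona group. The simplest area-preserving maps are
\[
s(x,y)=(y,-x),\qquad
\iota(x,y)=\Big(\frac1x,\,-x^2y\Big),\qquad
\tau_f(x,y)=(x,\,y+f(x)),
\]
where $f\in\Cbb(x)$. The first two are exact, and the {\em shear\/}
$\tau_f$ is exact precisely when $f$ is the derivative of a rational
function.

The purpose of this note is to show that no other maps are needed.

\begin{theorem}\label{main}
The group of area-preserving birational maps of $\Cbb^2$ is generated by
$s$, $\iota$, and the shears. The subgroup of exact maps is generated by
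$s$, $\iota$, and the exact shears.
\end{theorem}

The second statement bears on a classical problem. A birational map $G$
of $\Cbb^3$ is a {\em contact transformation\/} if
$G^*(dz-y\,dx)=\mu\cdot(dz-y\,dx)$ for a rational function $\mu$, its
{\em multiplier.} A birational map of the $(x,z)$-plane acts on slopes
$y=dz/dx$, and so defines a contact transformation, called a {\em point
transformation.} Another example is the {\em Legendre involution\/}
$(x,y,z)\mapsto(y,x,xy-z)$. Klein conjectured that these maps generate the
group of contact transformations (see \cite{Giz}, \cite{CD}).

\begin{theorem}\label{klein}
Every birational contact transformation of $\Cbb^3$ with constant
multiplier is a composition of point transformations and Legendre
involutions. If its first component has degree $n$ as a rational function
of $y$, then at most $n$ Legendre involutions are needed.
\end{theorem}

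Gizatullin proved Klein's conjecture for polynomial automorphisms
(\cite{Giz}); for these the multiplier is automatically constant. The
birational maps preserving the contact form were studied by Cerveau and
D\'eserti in \cite{CD}, where the notion of exact map and its relation
with contact transformations may be found, and where the birational case
of the conjecture is recorded as open. Theorem~\ref{klein} removes the
polynomial hypothesis in the case of constant multiplier.

The polynomial counterpart of Theorem~\ref{main} follows from Jung's
theorem (\cite{Jung}). For the form $dx\wedge dy/xy$, generators of the
corresponding group were found by Blanc (\cite{Blanc}), who proved a
conjecture of Usnich. More generally, Corti and Kaloghiros factored
volume-preserving maps into Sarkisov links when the form has logarithmic
poles (\cite{CK}). The form $dx\wedge dy$ has a triple pole at infinity,
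and is not covered by these results. Anticanonical surfaces with arbitrary
polar divisor, their different rulings, and the relation with transforms
of differential equations are studied by Rains (\cite{Rains}). I have not
found generators for either group of Theorem~\ref{main} in the literature.

The proof views the general curve in the pencil defined by the first
component of~$g$ as a cover of the $x$-line, and lowers the degree of this
cover. The strategy is taken from the reduction of rigid local systems by
Katz (\cite{Katz}), and from its extension to irregular connections by
Arinkin (\cite{Ari}) and Deligne. In that setting the roles of $s$ and
$\tau_f$ are played by the Fourier transform and by twisting with a
connection of rank one. The choice of an optimal branch at each point, and
the division into two cases according to whether one of these branches is
irregular, come from their work. The inequalities needed here are proved
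directly, with rigidity replaced by a resultant identity for a pencil of
curves.

In \S\ref{setup} we reduce both theorems to a statement about degrees,
Claim~\ref{mainclaim}, which is proved in \S\ref{proof}. In
\S\ref{remandex} we work out an example, and give applications to
singular plane cubics and to the Weyl skew field.

The hypothesis on the multiplier in Theorem~\ref{klein} is what allows us
to pass from $\Cbb^3$ to the plane. We make no claim about contact
transformations with nonconstant multiplier. The field $\Cbb$ may be
replaced throughout by any algebraically closed field of
characteristic~$0$.


\section{Set-up}\label{setup}

\subsection{}\label{moves}
For a M\"obius transformation $\varphi$, let
\[
\mu_\varphi(x,y)=\big(\varphi(x),\,y/\varphi'(x)\big).
\]
These maps preserve $y\,dx$, and $\varphi\mapsto\mu_\varphi$ is a
homomorphism. They lie in the group generated by $s$, $\iota$, and the
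exact shears. Indeed, $\iota$ corresponds to $\varphi(x)=1/x$. The
translations $(x+a,y)$ are conjugate under $s$ to shears with $f$
constant. The maps $(ax,y/a)$ belong to $\mathrm{SL}_2(\Cbb)$, which is
generated by $s$ and the linear shears. We may therefore add all
$\mu_\varphi$ to the generators in Theorem~\ref{main}.

Fix a field $K=\Cbb(u,v)$ of rational functions in two variables. A
{\em chart\/} is a pair $(x,y)$ of generators of $K$ over $\Cbb$ such that
$dx\wedge dy=du\wedge dv$. It is {\em exact\/} if $y\,dx-v\,du=db$ for
some $b\in K$. A {\em move\/} replaces a chart by its image under $s$,
under some $\mu_\varphi$, or under a shear. Moves given by exact maps will
be called exact; they take exact charts to exact charts.

If $g$ is area-preserving, take for $u,v$ the components of $g$. The
original coordinates then form a chart, which is exact if $g$ is. Thus
Theorem~\ref{main} says that every chart can be carried to $(u,v)$ by
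moves, and every exact chart by exact moves.

\subsection{}
For $h\in K$, let $\deg h$ be the degree of $h$ as a rational function of
$v$ with coefficients in $\Cbb(u)$. If $(x,y)$ is a chart and $x,u$ are
algebraically independent, then
\begin{equation}\label{degsym}
\deg x=[K:\Cbb(x,u)]
=\text{the degree of $u$ as a rational function of $y$}.
\end{equation}
If they are dependent, then both degrees are $0$.

\begin{lemma}\label{base}
Let $(x,y)$ be a chart with $\deg x=0$. Then
$(u,v)=\mu_\varphi\tau_f(x,y)$ for some $\varphi$ and $f$. If the chart is
exact, then so is $\tau_f$.
\end{lemma}

\begin{proof}
We have $x\in\Cbb(u)$, so $u$ is algebraic over $\Cbb(x)$. As $\Cbb(x)$ is
algebraically closed in $K=\Cbb(x,y)$, it follows that
$\Cbb(x)=\Cbb(u)$. Hence $u=\varphi(x)$ for a M\"obius transformation
$\varphi$. The form
\[
v\,du-y\,dx=(v\varphi'(x)-y)\,dx
\]
is closed, so its coefficient is a function $f(x)$ of $x$ alone. This
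gives the formula. If $f(x)\,dx=db$ with $b\in K$, then
$\partial b/\partial y=0$, so $b\in\Cbb(x)$ and $f=b'$.
\end{proof}

By induction on $\deg x$, Theorem~\ref{main} is a consequence of
Lemma~\ref{base} and the next statement.

\begin{claim}\label{mainclaim}
Let $(x,y)$ be a chart with $\deg x>0$. Then a sequence of moves carries
it to a chart $(x',y')$ with $\deg x'<\deg x$. If $(x,y)$ is exact, then
the moves may be chosen exact, with only one of them equal to $s$.
\end{claim}

\subsection{}
Claim~\ref{mainclaim} also implies Theorem~\ref{klein}. Let $G$ be a
contact transformation with constant multiplier $\mu$. After composing
with the point transformation $(x,y/\mu,z/\mu)$, which does not change the
first component, we may assume that $G$ preserves $\alpha=dz-y\,dx$.

The vector field $\partial/\partial z$ is the only one on which $\alpha$
takes the value $1$ and whose contraction with $d\alpha$ vanishes, so it
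is preserved by $G$. Therefore
\[
G=\big(u(x,y),\,v(x,y),\,z+b(x,y)\big),\qquad db=v\,du-y\,dx.
\]
The same applies to $G^{-1}$, so $g=(u,v)$ is an exact birational map. It
determines $G$ up to a translation of $z$, which is a point
transformation.

By \eqref{degsym}, Claim~\ref{mainclaim}, and Lemma~\ref{base}, $g$ is a
product of maps $\mu_\varphi$, exact shears $\tau_{F'}$, and at most $n$
copies of $s$. The first two kinds lift to the point transformations
defined by $(\varphi(x),z)$ and $(x,z+F(x))$. The map $s$ lifts to
$(y,-x,z-xy)$, which is the Legendre involution followed by the point
transformation $(x,-y,-z)$. All these lifts preserve $\alpha$, so their
product agrees with $G$ up to a translation of $z$.

It remains to prove Claim~\ref{mainclaim}.


\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{}
Let $k$ be an algebraic closure of $\Cbb(u)$, and let $\Gamma$ be the
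projective line over $k$ with coordinate $v$. A nonzero element $h\in K$
is a rational function on $\Gamma$, with $\deg h$ zeros and $\deg h$ poles
counted with multiplicity. We denote the point $v=\infty$ of $\Gamma$ by
$\infty_\Gamma$.

Fix a chart $(x,y)$ with $n=\deg x>0$.

\begin{lemma}\label{keylemma}
There is a chart $(x_1,y_1)=\mu_\varphi\tau_f(x,y)$ for which one of the
following holds:
\begin{enumerate}
\item[(i)] $\deg y_1<n$;
\item[(ii)] $\deg y_1<2n$, the function $x_1$ has $n$ simple poles on
$\Gamma$, and there is a constant $c\in\Cbb$ such that
$y_1=c/x_1+O(1/x_1^2)$ at each of these poles.
\end{enumerate}
If $(x,y)$ is exact, then $\tau_f$ may be chosen exact, with $c=0$ in
case~{\rm (ii)}.
\end{lemma}

We first deduce Claim~\ref{mainclaim}. In case (i), take
$(x',y')=s(x_1,y_1)=(y_1,-x_1)$.

In case (ii) we must have $c\ne0$, since otherwise the nonzero function
$y_1$ would have at least $2n$ zeros. In particular, this case does not
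arise for an exact chart. Take
\[
(x',y')=\Big(x_1-\frac c{y_1},\,y_1\Big),
\]
which is the image of $(x_1,y_1)$ under the conjugate of a shear by $s$.
At the $n$ poles of $x_1$, the function $y_1$ has simple zeros and
$c/y_1=x_1+O(1)$, so $x'$ is regular. The poles of $x'$ are thus the
remaining zeros of $y_1$, and $\deg x'=\deg y_1-n<n$.
\qed\medskip

The rest of this section contains the proof of Lemma~\ref{keylemma}.

\subsection{}
We view $x$ as a map $\Gamma\to\Pbb^1_k$ of degree $n$. The points of
$\Pbb^1(\Cbb)\subset\Pbb^1(k)$ will be called {\em constant,} and the
others {\em moving.}

Write $u=P(x,y)/Q(x,y)$ with $P,Q$ coprime polynomials over $\Cbb$. By
\eqref{degsym}, the polynomial $R(x,Y)=P(x,Y)-uQ(x,Y)$ has degree $n$ in
$Y$. Since $k(v)=k(x,y)$ has degree $n$ over $k(x)$, the roots of $R$ are
the $n$ conjugates $y_{(1)},\dots,y_{(n)}$ of $y$ over $k(x)$:
\[
R=A(x)\prod_{i=1}^n(Y-y_{(i)}),\qquad A\in k[x].
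\]
Let $\ell$ be the number of moving zeros of $A$, counted with
multiplicity.

\begin{lemma}\label{moving}
The function $y$ has at most $\ell$ poles over moving points. If
$\infty_\Gamma$ lies over a moving point, then $\ell>0$.
\end{lemma}

\begin{proof}
The coefficients of $R$ are polynomials in $x$. By Gauss's lemma, the
number of poles of $y$ over a point $a\in k$ is therefore at most
$\ord_aA$. This proves the first assertion.

If $x$ and $y$ were both regular at $\infty_\Gamma$, then $dx\wedge dy$
would be regular along the divisor $v=\infty$ of the
$(u,v)$-surface $\Pbb^1\times\Pbb^1$. But $du\wedge dv$ has a double pole
there. So if $\infty_\Gamma$ lies over a moving point, it is a pole
of~$y$.
\end{proof}

\subsection{}
Let $a$ be a constant point. Put $\xi=x-a$, or $\xi=1/x$ if $a=\infty$,
and write
\[
y\,dx=w\,d\xi.
\]
A {\em branch\/} at $a$ is one of the $n$ embeddings of $k(v)$, over
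$k(x)$, in the field of Puiseux series in $\xi$ with coefficients in $k$.
We number the branches, and write $h_i$ for the image of $h\in k(v)$
under the $i$-th one. (In \S\ref{conclusion} the symbols $x_1,y_1$ keep
their meaning from Lemma~\ref{keylemma}.) Each branch is centered at a
point of $\Gamma$ over $a$. If $e_i$ is the ramification index of that
point, then $h_i\in k((\xi^{1/e_i}))$.

Denote by $p(\cdot)=-\ord_\xi(\cdot)$ the pole order of a Puiseux series.
The number of poles of $h$ over $a$ is $\sum_i\max(p(h_i),0)$. Set
\[
r_i=\begin{cases}
1+1/e_i&\text{if the branch $i$ is centered at $\infty_\Gamma$,}\\
1-1/e_i&\text{otherwise.}
\end{cases}
\]
Note that $0\le r_i\le2$ and $r_i\ne1$. The condition
$dx\wedge dy=du\wedge dv$ tells us exactly where the series $w_i$ begins
to depend on $u$.

\begin{lemma}\label{expansion}
We have
\[
w_i=w_i^0+c_i\,\xi^{-r_i}+(\text{terms of smaller pole order}),
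\]
where $w_i^0$ is a finite sum of terms of pole order $>r_i$ with
coefficients in $\Cbb$, and $c_i\in k\smallsetminus\Cbb$.
\end{lemma}

\begin{proof}
Extend $\partial/\partial u$ from $\Cbb(u)$ to $k$; its kernel is $\Cbb$.
Let it act on Puiseux series coefficientwise. Derivations extend uniquely
to algebraic extensions, so every branch commutes with the partial
derivatives with respect to the transcendence basis $\xi,u$. From
$d\xi\wedge dw=dx\wedge dy=du\wedge dv$ we get
\[
\frac{\partial w_i}{\partial u}=-\frac{\partial v_i}{\partial\xi}.
\]
At a point $v=v_0$ of $\Gamma$ the function $v-v_0$ is a local parameter,
and at $\infty_\Gamma$ the function $1/v$ is one. Accordingly,
$v_i=v_0+\gamma\,\xi^{1/e_i}+\cdots$ or
$v_i=\gamma\,\xi^{-1/e_i}+\cdots$, with $\gamma\ne0$. In both cases
$\partial v_i/\partial\xi$ has pole order exactly $r_i$. Hence the first
coefficient of $w_i$ that is not in $\Cbb$ is that of $\xi^{-r_i}$.
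\end{proof}

For two branches $i,j$ at $a$, possibly equal, define
\[
\delta_a(i,j)=\max\big(p(w_i^0-w_j^0),\,r_i,\,r_j\big)\ge0.
\]
By Lemma~\ref{expansion},
\begin{equation}\label{triangle}
p(w_i-w_j^0)\le\delta_a(i,j).
\end{equation}

\begin{lemma}\label{sum}
Only finitely many of the numbers $\delta_a(i,j)$ are nonzero, and
\[
\sum_{a\in\Pbb^1(\Cbb)}\ \sum_{i,j=1}^n\delta_a(i,j)=2n(n-\ell).
\]
\end{lemma}

\begin{proof}
We compare two independent members of the pencil $P-uQ=0$. Let $u'$ be a
new indeterminate, and let $\Omega\supset k$ be an algebraic closure of
$\Cbb(u,u')$. Let $k'$ be the algebraic closure of $\Cbb(u')$ in $\Omega$,
so that $k\cap k'=\Cbb$. Choose a $\Cbb$-isomorphism $k\to k'$ taking $u$
to $u'$, and indicate its effect by a prime.

We have $p(w_i-w_j')=\delta_a(i,j)$. This is clear if $p(w_i^0-w_j^0)$
exceeds $r=\max(r_i,r_j)$. Otherwise $p(w_i-w_j')\le r$. The coefficient
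of $\xi^{-r}$ is then the difference of an element of $k$ and an element
of $k'$, not both in $\Cbb$, so it is nonzero.

Now take resultants with respect to $Y$, treating all polynomials as
having degree~$n$:
\[
\Pi:=\prod_{i,j}(y_{(i)}-y_{(j)}')
=\frac{\Res(P-uQ,\,P-u'Q)}{(AA')^n}
=\pm(u-u')^n\,\frac{\Res(P,Q)}{(AA')^n}.
\]
Here $\Res(P,Q)$ is a nonzero element of $\Cbb[x]$, because $P,Q$ are
coprime and at least one of them has degree $n$ in $Y$.

The pole orders of the rational differential $\Pi\cdot(dx)^{n^2}$ on
$\Pbb^1_\Omega$ add up to $2n^2$, zeros being counted negatively. At a
constant point $a$ this differential equals
$\prod_{i,j}(w_i-w_j')\cdot(d\xi)^{n^2}$, so its pole order is
$\sum_{i,j}\delta_a(i,j)$. By the displayed formula, the other points
contribute $2n\ell$ in all. The lemma follows.
\end{proof}

\subsection{}\label{choice}
At every constant point $a$, choose a branch $j$ for which
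$\sum_i\delta_a(i,j)$ is smallest, and call this minimum $m_a$. If a
branch centered at $\infty_\Gamma$ attains the minimum, we require the
chosen branch to be one of these. Put
\[
\eps=2n-\ell-\sum_a m_a.
\]

\begin{lemma}\label{slack}
We have $\eps\ge0$. If $\eps=0$, then at some constant point the chosen
branch is centered at $\infty_\Gamma$.
\end{lemma}

\begin{proof}
A minimum is at most the average, so Lemma~\ref{sum} gives
$\sum_am_a\le2n-2\ell$. That is, $\eps\ge\ell$. If $\eps=0$, then $\ell=0$
and at each constant point all branches attain the minimum. By
Lemma~\ref{moving}, $\infty_\Gamma$ lies over a constant point, and our
rule selects a branch centered there.
\end{proof}

Let $j$ be the branch chosen at $a$. Let $\eta_a$ be the sum of the terms
of $w_j^0$ with integer exponent, and let
\[
\rho_a=p(w_j-\eta_a).
\]
Since $r_j\ge0$, we have $\eta_a\in\xi^{-1}\Cbb[\xi^{-1}]$. Also,
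$\eta_a=0$ for all but finitely many $a$, as $y$ has finitely many poles.
Either $\rho_a=r_j$, or $\rho_a>r_j$ and $\rho_a$ is the largest
nonintegral pole order of a term of $w_j^0$. In particular $\rho_a\ne1$.
We call $a$ {\em regular\/} if $\rho_a<1$, and {\em irregular\/} if
$\rho_a>1$.

If the chosen branch is centered at $\infty_\Gamma$, then $a$ is
irregular. If $a$ is regular, then $r_j=1-1/e_j$. As no element of
$\frac1{e_j}\Zbb$ lies strictly between $r_j$ and $1$, we conclude that
\begin{equation}\label{regular}
w_j^0=\eta_a\qquad\text{when $a$ is regular.}
\end{equation}

\subsection{}
Next we examine the irregular points. Let $a$ be one, with chosen branch
$j$, and abbreviate $r=r_j$, $\rho=\rho_a$. For $t\ge0$, let
\[
N(t)=\#\{i:\delta_a(i,j)<t\},\qquad\text{so that}\qquad
m_a=\int_0^\infty\big(n-N(t)\big)\,dt.
\]
We have $N(t)=0$ for $t\le r$.

Suppose that $\rho>r$. Then $\rho$ has a denominator $q\ge2$, which
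divides $e_j$, and
\begin{equation}\label{galois}
N(t)\le n/q\qquad\text{for }t\le\rho.
\end{equation}
Indeed, let $\gamma\ne0$ be the coefficient of $\xi^{-\rho}$ in $w_j$. If
$\delta_a(i,j)<\rho$, then $w_i$ has the same coefficient. The monodromy
around $\xi=0$ permutes the branches, and multiplies the coefficient of
$\xi^{-\rho}$ by a primitive $q$-th root of unity $\zeta$. So each of the
$q$ values $\gamma,\zeta\gamma,\dots,\zeta^{q-1}\gamma$ is taken by the
same number of branches, and \eqref{galois} follows.

\begin{lemma}\label{irregular}
There is at most one irregular point. If there is one, then
\[
I:=\int_0^{\max(2,\rho)}N(t)\,dt\ <\ n+\eps.
\]
\end{lemma}

\begin{proof}
We first show that at any irregular point
\begin{equation}\label{uptotwo}
\int_0^2N(t)\,dt\le n,
\end{equation}
with strict inequality if $j$ is centered at $\infty_\Gamma$. In that case
$r>1$, and the integral is at most $n(2-r)<n$. In the other case
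$r<1<\rho$, so \eqref{galois} applies. Since $r\ge1-1/q$ and
$\rho\ge1+1/q$, we find
\[
\int_0^2N(t)\,dt\le\frac nq\cdot\frac2q+n\Big(1-\frac1q\Big)\le n.
\]

By \eqref{uptotwo}, $m_a\ge n$ at an irregular point, and $m_a>n$ if the
chosen branch is centered at $\infty_\Gamma$. If there were two irregular
points, we would have $\sum m_a\ge2n$, hence $\eps=0$. By
Lemma~\ref{slack}, some irregular point would then have $m_a>n$. This
gives $\sum m_a>2n$, contradicting $\eps\ge0$.

Let now $a$ be the unique irregular point. By Lemma~\ref{slack}, one of
the following holds:
\begin{itemize}
\item $j$ is centered at $\infty_\Gamma$, and it suffices to prove $I<n$;
\item $j$ is not centered at $\infty_\Gamma$, so $\eps>0$, and it suffices
to prove $I\le n$.
\end{itemize}
For $\rho\le2$ this has just been done. Assume $\rho>2$. Then $\rho>r$,
and \eqref{galois} and the definition of $\eps$ give
\begin{equation}\label{two}
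qI\le n(\rho-r),\qquad n\rho-I\le m_a\le2n-\eps.
\end{equation}
Eliminating $\rho$, we obtain $(q-1)I\le n(2-r)$.

In the first case $r>1$, so $I<n$. In the second case
$r\ge1-1/q\ge1/2$. If $q\ge3$, then $I\le3n/4$. If $q=2$, then
\eqref{two} gives $I\le\frac n2(\rho-\frac12)$, and hence
\[
2n>n\rho-I\ge\frac n2\Big(\rho+\frac12\Big).
\]
Thus $2<\rho<7/2$. As $\rho$ has denominator $2$, it equals $5/2$, and
$I\le n$.
\end{proof}

\subsection{}\label{conclusion}
We can now construct the chart of Lemma~\ref{keylemma}. If there is an
irregular point, call it $a_0$. If there is none, let $a_0\in\Cbb$ be a
point over which $x$ is unramified and $y$ has no poles.

There is a rational $1$-form $\eta$ on $\Pbb^1_\Cbb$ whose polar part is
$\eta_a\,d\xi$ at every $a\ne a_0$, and is $\eta_{a_0}\,d\xi$ up to a
multiple of $d\xi/\xi$ at $a_0$. Indeed, the only obstruction to
prescribing polar parts on $\Pbb^1$ is that the residues must add up to
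zero. Let $x_1=\varphi(x)$ be a coordinate on $\Pbb^1_\Cbb$ with its pole
at $a_0$, and define $y_1$ by
\[
y_1\,dx_1=y\,dx-\eta.
\]
Then $(x_1,y_1)=\mu_\varphi\tau_f(x,y)$, with $f=-\eta/dx$.

We count the poles of $y_1$ on $\Gamma$. The form $dx_1$ has a double pole
at $a_0$, and no other zeros or poles. Over the moving points $\eta$ is
regular, so $y_1$ has at most $\ell$ poles there, by Lemma~\ref{moving}. A
constant point $a\ne a_0$ is regular. By \eqref{regular} and
\eqref{triangle}, each branch at $a$ satisfies
\[
p(w_i-\eta/d\xi)\le\delta_a(i,j),
\]
so $y_1$ has at most $m_a$ poles over $a$.

\subsubsection{}
Suppose that $a_0$ is irregular. Since $\rho>1$, the adjustment of the
residue does not affect the bound $p(w_j^0-\eta/d\xi)\le\rho$. Put
$\bar\rho=\max(2,\rho)$. By \eqref{triangle}, the number of poles of
$y_1$ over $a_0$ is at most
\begin{align*}
\sum_i\Big(\max\big(\delta_{a_0}(i,j),\bar\rho\big)-2\Big)
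&=n(\bar\rho-2)+\int_{\bar\rho}^\infty\big(n-N(t)\big)\,dt\\
&=m_{a_0}-2n+I.
\end{align*}
Adding all contributions and using Lemma~\ref{irregular},
\[
\deg y_1\le\ell+\sum_am_a-2n+I=I-\eps<n.
\]
This is case (i) of Lemma~\ref{keylemma}.

\subsubsection{}
Suppose that all constant points are regular. Then $\eps>0$, by
Lemma~\ref{slack}. The poles of $x_1$ are the $n$ points over $a_0$, and
they are simple. At each of them $y\,dx$ is regular, while $\eta$ has at
most a simple pole, with residue $c=\res_{a_0}\eta$. Therefore
$y_1=c/x_1+O(1/x_1^2)$ at these points. In particular $y_1$ has no poles
over $a_0$, and
\[
\deg y_1\le\ell+\sum_am_a=2n-\eps<2n.
\]
This is case (ii).

\subsubsection{}
Finally, assume that the chart $(x,y)$ is exact, say $y\,dx=v\,du+db$. On
the curve $\Gamma$, where $u$ is a constant, this reads $y\,dx=db$. Hence
no series $w_i=\partial b_i/\partial\xi$ contains a term in $\xi^{-1}$,
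and the same is true of each $\eta_a$. So $\eta$ has no residue at the
points $a\ne a_0$, and consequently none at $a_0$. It follows that $\eta$
is the differential of a rational function of $x$. Thus $\tau_f$ is exact,
and $c=0$ in case (ii).

This proves Lemma~\ref{keylemma}, and with it Claim~\ref{mainclaim} and
Theorems~\ref{main} and~\ref{klein}.


\section{Further remarks and examples}\label{remandex}

\subsection{An example}
Let $h=(x^2-1)y^2$, and consider the map $g=(u,v)$ given by
\[
u=\frac{x(h+1)+2(x^2-1)y}{h-1},\qquad
v=\frac{y(h-1)}{h+1+2xy}.
\]
To see that it is birational and area-preserving, write
$x=\frac12(t+t^{-1})$ and $y=2\theta/(t-t^{-1})$. This identifies the
$(x,y)$-plane birationally with the quotient of the $(t,\theta)$-plane by
$(t,\theta)\mapsto(t^{-1},-\theta)$, and $y\,dx=\theta\,dt/t$. The map $g$
is induced by
\[
(t,\theta)\longmapsto\Big(t\,\frac{\theta+1}{\theta-1},\ \theta\Big).
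\]
In particular $v\,du-y\,dx=-d\log(h-1)$, so $g$ is area-preserving but not
exact.

Here $n=2$, and
\[
R=(x-u)(x^2-1)Y^2+2(x^2-1)Y+(x+u),
\]
so $\ell=1$. At $a=\pm1$ the two branches are conjugate, with $r_i=1/2$
and $w_i^0=0$. Hence $m_{\pm1}=1$, and by Lemma~\ref{sum} all other $m_a$
vanish. The only nonzero polar part is $\eta_\infty=\xi^{-1}$. All points
are regular, and we may take $a_0=0$ and $\eta=-dx/x$. Then
\[
x_1=\frac1x,\qquad y_1=-x(xy+1),\qquad c=-1,
\]
and $x'=x_1+1/y_1=y/(xy+1)$ has degree $1$. Indeed, a direct computation
gives
\[
\frac1u=x'+\Big(y_1-\frac{2x'}{x'^2-1}\Big)^{-1}.
\]
Writing $\beta(x,y)=(x+1/y,\,y)$, which is the conjugate of a shear by
$s$, we arrive at the factorization
\[
g=\tau_{1/x}\circ\iota\circ\beta\circ\tau_{-2x/(x^2-1)}
\circ\beta\circ\iota\circ\tau_{1/x}.
\]

\subsection{Singular cubics}
A rational $2$-form without zeros on $\Pbb^2$ is determined up to a scalar
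by its polar divisor, which is a cubic. Theorem~\ref{main} applies to
every such form whose poles are not logarithmic.

\begin{corol}
Let $\omega$ be a rational $2$-form on $\Pbb^2$ whose polar divisor is a
cubic that is not a reduced curve with normal crossings. Then $\omega$ is
birationally equivalent to $dx\wedge dy$. Hence the group of birational
maps preserving $\omega$ is conjugate to the group generated by $s$,
$\iota$, and the shears.
\end{corol}

\begin{proof}
The cubic is cuspidal, or a conic with a tangent line, or a union of three
concurrent lines, possibly repeated. Up to a scalar,
$\omega=dx\wedge dy/F$ in suitable affine coordinates, where $F$ is
respectively $y^2-x^3$, $y(y-x^2)$, or a cubic form in $x,y$.

Give $(x,y)$ the weights $(2,3)$, $(1,2)$, or $(1,1)$. In each case
$\omega$ has weight $-1$. Choose monomial coordinates $\sigma,t$ of
weights $0$ and $-1$. Then $\omega=\psi(\sigma)\,d\sigma\wedge dt$ for a
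rational function $\psi$, that is,
$\omega=d\sigma\wedge d(\psi(\sigma)t)$.
\end{proof}

\subsection{Quantization}
Let $W$ be the algebra generated over $\Cbb[\hbar]$ by $x,y$ with the
relation $yx-xy=\hbar$, and let $D$ be its skew field of fractions. Since
$W/\hbar W=\Cbb[x,y]$ is a domain, the order of divisibility by $\hbar$
extends to a valuation of $D$. Its valuation ring $\cO$ has residue field
$\Cbb(x,y)$. A $\Cbb[\hbar]$-automorphism of $\cO$ induces an automorphism
of the residue field that preserves the Poisson bracket, that is, an
area-preserving birational map.

\begin{corol}
Every area-preserving birational map of $\Cbb^2$ is induced by a
$\Cbb[\hbar]$-automorphism of $\cO$.
\end{corol}

\begin{proof}
By Theorem~\ref{main}, it is enough to lift the generators. The formula
for $s$ defines an automorphism of $W$. The formulas for $\iota$ and
$\tau_f$ define automorphisms of the ring of differential operators
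$\Cbb(\hbar,x)[y]$, where $y=\hbar\,d/dx$. All of these extend to $D$. In
each case the images of $x$ and $y$ lie in $\cO$ and have algebraically
independent residues. So elements of $W\smallsetminus\hbar W$ are sent to
units of $\cO$, and the valuation is preserved.
\end{proof}

No completion with respect to $\hbar$ is taken here: the lifts are given
by finite rational expressions in the noncommuting variables $x$ and $y$.


\begin{thebibliography}{99}

\bibitem{Ari}
D.~Arinkin, {\em Rigid irregular connections on $\Pbb^1$},
Compos. Math. {\bf 146} (2010), 1323--1338.

\bibitem{Blanc}
J.~Blanc, {\em Symplectic birational transformations of the plane},
Osaka J. Math. {\bf 50} (2013), 573--590.

\bibitem{CD}
D.~Cerveau and J.~D\'eserti, {\em Birational maps preserving the contact
structure on $\Pbb^3_\Cbb$}, J. Math. Soc. Japan {\bf 70} (2018),
573--615.

\bibitem{CK}
A.~Corti and A.-S.~Kaloghiros, {\em The Sarkisov program for Mori fibred
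Calabi--Yau pairs}, Algebr. Geom. {\bf 3} (2016), 370--384.

\bibitem{Giz}
M.~Gizatullin, {\em Klein's conjecture for contact automorphisms of the
three-dimensional affine space}, Michigan Math. J. {\bf 56} (2008),
89--98.

\bibitem{Jung}
H.~W.~E.~Jung, {\em \"Uber ganze birationale Transformationen der Ebene},
J. Reine Angew. Math. {\bf 184} (1942), 161--174.

\bibitem{Katz}
N.~M.~Katz, {\em Rigid local systems}, Annals of Mathematics Studies 139,
Princeton University Press, 1996.

\bibitem{Rains}
E.~M.~Rains, {\em Generalized Hitchin systems on rational surfaces},
arXiv:1307.4033.

\end{thebibliography}

\end{document}
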